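\documentclass[a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dm}{dem}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rest}{rest}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\Tube}{Tube}
\newcommand{\lpcut}{\mathsf{lpcut}}
\newcommand{\algcut}{\mathsf{algcut}}
\newcommand{\Close}{\textsc{Close}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cone}{\mathcal C}

\begin{document}

\title{Approximating Vertex Sparsest Cut in Planar Graphs\\ via Shallow Cut Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The vertex sparsest cut problem asks for a set of vertices that minimizes the ratio of its capacity to the demand it disconnects. In planar graphs with \emph{edge} capacities, Cohen-Addad, Gupta, Klein and Li (STOC 2021) obtained a $(2+\eps)$-approximation in quasi-polynomial time, and OpenAI (2026) proved that the flow--cut gap is bounded. For \emph{vertex} capacities and arbitrary demands, no constant factor was known.

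We give a deterministic polynomial-time $20$-approximation for this problem. As the problem is $\mathsf{APX}$-hard, this determines its approximability up to the value of the constant. The proof has two parts:
\begin{itemize}
\item[(i)] Apart from two expensive vertices per cycle, an optimal separator can be paid for one dual cycle at a time. This leads to a greedy algorithm with two levels.
\item[(ii)] Some near-optimal dual cycle appears in a polynomial-size search structure in which any two vertices are three conditioning steps apart.
\end{itemize}
The second part carries the \emph{combinatorial diameter} method of Chalermsook et al.\ over to graphs of unbounded treewidth.
\end{abstract}

\section{Introduction}

Suppose that the vertices of a graph carry capacities and that pairs of vertices carry demands. In the vertex sparsest cut problem we delete a set of vertices, and we want its capacity to be as small as possible relative to the demand it disconnects. Feige, Hajiaghayi and Lee~\cite{FHL} gave an $O(\log n)$-approximation for arbitrary demands, and a constant factor for product demands in graphs that exclude a fixed minor. For arbitrary demands, Brinkman, Karagiozova and Lee~\cite{BKL} reached $O(\sqrt{\log n})$ in series-parallel graphs. Lee, Mendel and Moharrami~\cite{LMM} proved that the flow--cut gap is constant in planar graphs whose terminals all lie on one face.

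Much more is known for planar graphs with edge capacities. Rao's factor $O(\sqrt{\log n})$~\cite{Rao} was improved to $2+\eps$, in quasi-polynomial time, by Cohen-Addad, Gupta, Klein and Li~\cite{CGKL}. A recent preprint of OpenAI~\cite{OAI} shows that planar metrics embed into $L_1$ with constant distortion, which bounds the flow--cut gap. Neither theorem covers vertex capacities. The textbook reduction replaces each vertex by an arc, and so produces a directed graph that is no longer planar. To our knowledge the following question has remained open, even for quasi-polynomial time:
\begin{quote}
Does vertex sparsest cut with arbitrary demands admit a constant-factor approximation in planar graphs?
\end{quote}

\paragraph{Wider context.}
Vertex capacities change the shape of an optimal solution. A sparsest edge cut of a planar graph can be taken to be one cycle of the dual. A deleted vertex, however, is paid for once no matter how many pieces it cuts off, so a sparsest separator may consist of many cycles that share their most expensive points. Vertex weights need separate arguments in other planar problems too, such as Steiner tree~\cite{DHK} and directed multicut~\cite{CJ}.

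\subsection{Our Results}

We answer the question affirmatively.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time $20$-approximation for vertex sparsest cut with arbitrary demands in planar graphs.
\end{theorem}

Some constant loss is necessary. Edge sparsest cut is $\mathsf{NP}$-hard to approximate within $17/16-\eps$ in series-parallel graphs~\cite{GTW}. It becomes a vertex instance if we subdivide every edge, move its capacity to the new vertex, and make the old vertices prohibitively expensive.

Our algorithm has to \emph{find} sparse edge cuts in polynomial time, and its ratio depends on the constant with which it does so. We therefore prove the following tool.

\begin{theorem}\label{thm:edge}
For every fixed $\eps>0$ there is a deterministic polynomial-time $(16/7+\eps)$-approximation for edge sparsest cut with arbitrary demands in planar graphs.
\end{theorem}

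\subsection{Overview of Techniques}

An optimal separator splits into dual cycles, but one vertex may lie on many of them. We show that this is harmful only for the two most expensive vertices of each cycle. The algorithm enumerates these two vertices and then collects cheap cycles through them until they are paid for. The greedy rule is in the spirit of Klein and Ravi~\cite{KR}, and the counting rests on Euler's formula, as in~\cite{DHK}.

To find a single cycle we use the main idea of Chalermsook, Kaul, Mnich, Spoerhase, Uniyal and Vaz~\cite{CKMSUV}. They studied the conditional rounding of Sherali--Adams solutions along a tree decomposition~\cite{CKR,GTW}. They showed that its loss is governed by the \emph{combinatorial diameter}, the number of non-redundant bags between two vertices. In polynomial time each bag may remember $O(\log n)$ bits, and they spend these bits on making the diameter small.

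A planar graph has no narrow tree decomposition, so we decompose the unknown cycle instead. We cut it into about $\sqrt{\log n}$ pieces and recurse, to depth $O(\log n/\log\log n)$. Our main technical point is that a piece, together with a territory that it owns exclusively, can be described in $O(\log\log n)$ bits once its parent is known. Every piece can therefore remember the descriptions of all its ancestors. It forgets their siblings, just as a bag remembers only adhesions in the work of Cohen-Addad, M\"omke and Verdugo~\cite{CMV}. The result is a structure of combinatorial diameter two.

Three ingredients yield the short descriptions. First, we cut off loops until the cycle is a quasi-geodesic closed by a shortest path. This is related to the patching in~\cite{CGKL} and to the surgery on curves in~\cite{CGHS}. Second, pieces end at portals on shortest-path separators, as in Thorup's distance oracle~\cite{Thorup}. Third, territories are delimited by color coding~\cite{AYZ} on sparse covers.

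\subsection{Conclusion \& Open Problems}

We have not optimized the constant $20$, and the exponent of the running time is very large. Our algorithm does not round the multicommodity flow relaxation, so we do not decide whether the vertex-capacitated flow--cut gap of planar graphs is bounded. We also leave open the extension of Theorem~\ref{thm:main} to graphs that exclude a fixed minor.

\section{Preliminaries}

\paragraph{The two problems.}
We are given a graph $G=(V,E)$ and nonnegative rational demands on pairs of distinct vertices, not all zero. In the \emph{vertex} problem, vertices have positive capacities. A set $U\subseteq V$ \emph{separates} $\{s,t\}$ if $G-U$ has no $s$--$t$ path; this includes the case that $s$ or $t$ lies in $U$. We minimize $\cp(U)/\dm(U)$, where $\dm(U)$ is the separated demand. (Counting a pair with one endpoint in $U$ only half, as in~\cite{LMM}, changes the objective by at most a factor $2$.) In the \emph{edge} problem, edges have positive capacities, and we minimize $\cp(\delta(S))/\dm(S)$ over $S\subseteq V$. Here $\dm(S)$ is the demand with exactly one endpoint in $S$.

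In both problems $\Phi$ denotes the optimum. We may assume that $G$ is connected: either some demand joins two components and $\Phi=0$, or the components can be treated one at a time.

\paragraph{Duality.}
Let $H$ be the dual of a connected plane graph $G$. We identify their edge sets, and we identify the faces of $H$ with $V$. Edge sets are added modulo $2$, and a walk stands for the set of edges that it uses an odd number of times. An edge set $D$ is \emph{even} if all its degrees in $H$ are even. This holds exactly when $D=\delta(S)$ for some $S\subseteq V$, which is unique up to complementation. We then write $\dm(D)=\dm(S)$. Whether $D$ separates a given pair is additive modulo $2$, so
\begin{equation}\label{eq:subadd}
\dm(D+D')\le\dm(D)+\dm(D').
\end{equation}

\begin{observation}\label{obs:side}
If $Y\subseteq V(H)$ is connected and no edge of $\delta(S)$ has an end in $Y$, then all faces incident with $Y$ lie on the same side of $S$.
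\end{observation}

Indeed, consecutive faces around a vertex of $Y$ are joined by an uncut edge, and adjacent vertices share a face.

\paragraph{Tools from the literature.}
We write $d$ for distance in $H$ and $B(z,\rho)$ for closed balls. Logarithms are binary. We use three results, each with a deterministic polynomial-time construction.
\begin{description}
\item[Path separators~\cite{LT,Thorup}.] Given a connected planar graph with nonnegative vertex weights and a rooted spanning tree, there are three tree paths starting at the root whose removal leaves components of at most half the total weight.
\item[Sparse covers~\cite{BLT}.] For every planar graph and every $\varrho>0$ there is a family of clusters of diameter at most $32\varrho$ such that each ball of radius $\varrho$ lies in some cluster and each vertex lies in at most $18$ clusters. Assign every vertex to a cluster containing its ball. This gives a partition $\mathcal P_\varrho$ whose parts have diameter at most $32\varrho$, and every ball of radius $\varrho$ meets at most $18$ parts.
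\item[Universal sets~\cite{NSS}.] For a ground set of size $g$ and for $k=O(\log g)$, there are $2^{O(k)}\log g$ two-colorings that between them realize every pattern on every set of at most $k$ elements.
\end{description}

\section{Algorithm and Cut Schemes}

We first define the search structure and state the two results about it that give Theorem~\ref{thm:edge}. We then describe the algorithm for the vertex problem and analyze it.

\subsection{The Central Notion: Cut Schemes}

\begin{definition}[Cut scheme]
A \emph{cut scheme} on $V$ is a rooted tree in which each node $\nu$ has a set $T_\nu\subseteq V$ and a nonempty list of \emph{moves}. The root has the set $V$, and the set of a child is contained in that of its parent. A move $m$ at $\nu$ consists of
\begin{itemize}
\item a nonnegative \emph{price};
\item a set $\ch(m)$ of children of $\nu$ whose sets are pairwise disjoint;
\item a sign $\pm1$ for every vertex of $T_\nu$ that lies in none of these sets.
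\end{itemize}
The \emph{size} of the scheme is its number of nodes and moves.
\end{definition}

\begin{definition}[Selection]
A \emph{selection} chooses a move $m$ at the root and continues recursively at every node of $\ch(m)$. It gives each vertex exactly one sign, and so defines a cut. Its price is the sum of the prices of its moves. The scheme is \emph{sound} if the price of every selection is positive and at least the capacity of its cut.
\end{definition}

Several moves may share a child, and this is what keeps our schemes small. To compare with~\cite{CKMSUV}, regard a move and the nodes above it as a bag. Only three bags matter for a pair $s,t$: the one that signs $s$, the one where $s$ and $t$ part, and the one that signs $t$.

\begin{theorem}\label{thm:round}
Given a sound scheme for an edge instance, we can find, in time polynomial in the size of the scheme and the instance, a cut whose sparsity is at most $16/7$ times the least ratio of price to separated demand of any selection.
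\end{theorem}

Call an edge instance \emph{normalized}, with parameter $n$, if the following hold. The graph $G$ is a connected plane multigraph with unit capacities and at most $n$ vertices. Its dual $H$ has $N\le n^5$ vertices. Moreover, $H$ arises from a graph with at most $2n$ \emph{branch vertices} by replacing each edge with a path of at least $n^2$ edges. By Lemma~\ref{lem:normal}, restricting to such instances, with $n$ large in terms of $\eps$, loses only a factor $1+\eps$.

\begin{theorem}\label{thm:scheme}
Fix $\eps\in(0,1)$. For a normalized instance with $n$ large enough, we can build in polynomial time a sound scheme that has a selection whose ratio of price to separated demand is at most $(1+2\eps)\Phi$.
\end{theorem}

Theorem~\ref{thm:edge} follows from these two statements after rescaling $\eps$. We prove Theorem~\ref{thm:round} in Section~\ref{sec:round} and Theorem~\ref{thm:scheme} in Section~\ref{sec:scheme}.

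\subsection{Description of the Algorithm}

\paragraph{Rings.}
Let $G$ be a connected plane instance of the vertex problem. Attach a pendant edge $e_v$ to every $v\in V$. The graph $G^\circ$ has one vertex for each edge of the enlarged graph. For every $v\in V$, it joins the edges that are consecutive around $v$. These connections form a cycle, the \emph{ring} of $v$, which bounds a face of $G^\circ$. Each edge of this ring gets capacity $\cp(v)/2$. The demand of $\{s,t\}$ is placed on $\{e_s,e_t\}$. Walks in $G$ correspond to sequences of overlapping rings, which gives the following.

\begin{observation}\label{obs:rings}
A set $U$ separates $\{s,t\}$ if and only if deleting the edges of the rings of $U$ disconnects $e_s$ from $e_t$.
\end{observation}

Let $H^\circ$ be the dual of $G^\circ$, and identify $v$ with the vertex of $H^\circ$ inside its ring. Every edge of $H^\circ$ has exactly one end in $V$. For a simple cycle $\gamma$ of $H^\circ$, let $V(\gamma)$ be the set of vertices of $V$ on it. Then $\gamma$ is a cut of $G^\circ$ of capacity $\cp(V(\gamma))$.

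\paragraph{The greedy procedure.}
The optimum lies between $\min_v\cp(v)/\dm(V)$ and $\cp(V)/\dm(V)$. By trying polynomially many values we may assume that we know a number $\lambda$ with $\Phi\le\lambda\le\frac{20}{19}\Phi$. For $U\subseteq U'$, call $U'$ a \emph{$\theta$-extension} of $U$ if
\[
\cp(U')-\cp(U)\le\theta\,\bigl(\dm(U')-\dm(U)\bigr).
\]

\medskip\noindent
\fbox{\parbox{0.97\textwidth}{
\textbf{Subroutine $\Close(U)$.} Repeat the following.
\begin{enumerate}
\item If $U$ separates all demand, return $U$.
\item Delete the edges of the rings of $U$ from $G^\circ$, and drop the demands separated by $U$. Compute a $7/3$-approximate sparsest cut $S$ of this instance by Theorem~\ref{thm:edge}.
\item Let $U'$ consist of $U$ and all vertices whose rings are cut by $S$. If $U'$ is a $7\lambda$-extension of $U$, replace $U$ by $U'$. Otherwise return $U$.
\end{enumerate}
\textbf{Main routine.} For every $u\in V$, start with $U_u=\{u\}$. While there is a $v\in V$ such that $\Close(U_u\cup\{v\})$ is a $14\lambda$-extension of $U_u$ different from $U_u$, replace $U_u$ by it. Output the sparsest of the sets $U_u$.
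}}
\medskip

Every replacement enlarges the current set, so the running time is polynomial. The analysis needs two lemmas. The first describes the subroutine.

\begin{lemma}\label{lem:close}
The set $\bar U=\Close(U)$ is a $7\lambda$-extension of $U$. For every simple cycle $\gamma$ of $H^\circ$, the pairs separated by $\gamma$ but not by $\bar U$ have total demand at most $\cp(V(\gamma)\setminus U)/(3\lambda)$.
\end{lemma}
\begin{proof}
The first claim follows by summing over the replacements. The second is trivial if $\bar U$ separates all demand, so consider the last cut $S$ and the rejected set $U'$. A ring that is cut loses at least two edges, so $S$ has capacity at least $\cp(U')-\cp(\bar U)$. By Observation~\ref{obs:rings}, the remaining demand that $S$ separates is at most $\dm(U')-\dm(\bar U)$. Hence $S$ has sparsity above $7\lambda$, and every cut of the last instance has sparsity above $3\lambda$. In that instance $\gamma$ has capacity $\cp(V(\gamma)\setminus\bar U)$.
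\end{proof}

The second lemma describes the optimum. Order $V$ by non-increasing capacity. For a cycle $\gamma$ of $H^\circ$, let $u(\gamma)$ and $v(\gamma)$ be the first two vertices of $V(\gamma)$, with $v(\gamma)=u(\gamma)$ if there is only one. We call $(u(\gamma),v(\gamma))$ its \emph{hub pair}, and we let $\rest(\gamma)$ be the set of remaining vertices of $V(\gamma)$.

\begin{lemma}\label{lem:hubs}
For every $U^*\subseteq V$ there is a list $\mathcal Z$ of simple cycles of $H^\circ$, all with $V(\gamma)\subseteq U^*$, such that:
\begin{enumerate}
\item every pair separated by $U^*$ is separated by at least two entries of $\mathcal Z$;
\item $\sum_{\gamma\in\mathcal Z}\cp(\rest(\gamma))\le2\cp(U^*)$;
\item $\sum\cp(v)\le3\cp(U^*)$, where the sum ranges over the distinct hub pairs $(u,v)$ of $\mathcal Z$ with $u\ne v$.
\end{enumerate}
\end{lemma}

We show first how the two lemmas give the main theorem.

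\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $19\lambda\le20\Phi$, it suffices to show that some $U_u$ has sparsity at most $19\lambda$. Suppose not. Each $U_u$ is a $14\lambda$-extension of $\{u\}$, so
\[
19\lambda\dm(U_u)<\cp(U_u)\le\cp(u)+14\lambda\dm(U_u).
\]
Thus $\dm(U_u)\le\cp(u)/(5\lambda)$.

Put $U_{uv}=\Close(U_u\cup\{v\})$ and $g_{uv}=\dm(U_{uv})-\dm(U_u)$. By Lemma~\ref{lem:close},
\[
\cp(U_{uv})-\cp(U_u)\le\cp(\{v\}\setminus U_u)+7\lambda g_{uv}.
\]
The main routine stopped, so either $U_{uv}=U_u$ or the left side exceeds $14\lambda g_{uv}$. In both cases $g_{uv}\le\cp(\{v\}\setminus U_u)/(7\lambda)$. In particular $g_{uu}=0$.

Apply Lemma~\ref{lem:hubs} to an optimal set $U^*$. Consider a pair that is separated by $U^*$ but not by $U_{uv}$ for any hub pair $(u,v)$ of $\mathcal Z$. Two entries $\gamma$ separate it. For each of them the pair is counted in Lemma~\ref{lem:close}, applied with $U=U_{u(\gamma)}\cup\{v(\gamma)\}$. Therefore
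\begin{align*}
\dm(U^*)&\le\sum_{u\in U^*}\dm(U_u)+\sum_{\text{hub pairs}}g_{uv}+\frac12\sum_{\gamma\in\mathcal Z}\frac{\cp(\rest(\gamma))}{3\lambda}\\
&\le\Bigl(\frac15+\frac37+\frac13\Bigr)\frac{\cp(U^*)}{\lambda}<\frac{\cp(U^*)}{\Phi}=\dm(U^*),
\end{align*}
a contradiction.
\end{proof}

\subsection{Step 1: From Separators to Cycles}

\begin{proof}[Proof of Lemma~\ref{lem:hubs}]
Let $J$ be the subgraph of $H^\circ$ formed by the edges incident with $U^*$. Consider the blocks of $J$ that contain a cycle, each as a plane graph of its own. Every face of such a block is bounded by a simple cycle. The list $\mathcal Z$ has one entry for each face of each of these blocks.

Suppose that $U^*$ separates a pair. By Observation~\ref{obs:rings}, so does an even subset of $J$. This subset is a sum of entries of $\mathcal Z$, so some entry separates the pair. The entries of one block sum to zero, so a second entry separates it as well. This proves the first claim.

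Let $U_k$ denote the first $k$ vertices of $U^*$, and let $k_B$ be the number of them in a block $B$. The incidence graph between blocks and vertices is a forest. Hence $\sum_B(k_B-1)^+\le k$, where $t^+=\max\{t,0\}$.

Fix $B$. In every face with at least three vertices of $U_k$ on its boundary, place a new vertex and join it to those vertices. If there are $f\ge1$ such faces, we get a simple bipartite planar graph, which has at most $2(f+k_B)-4$ edges. Thus
\[
\sum_{\gamma\text{ from }B}|\rest(\gamma)\cap U_k|=\sum_{\gamma\text{ from }B}\bigl(|V(\gamma)\cap U_k|-2\bigr)^+\le2(k_B-1)^+.
\]
Next, for each distinct hub pair $(u,v)$ of $B$ with $u\ne v\in U_k$, draw an edge $uv$ inside one face that has this hub pair. Different pairs use different faces, and $u\in U_k$. We get a simple planar graph on $k_B$ vertices, so there are at most $3(k_B-1)^+$ such pairs.

Summing over the blocks, the sums in the second and third claims have at most $2k$ and $3k$ terms from $U_k$, respectively, for every $k$. The capacities are non-increasing, so both claims follow by summation by parts.
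\end{proof}

\subsection{Step 2: Rounding a Scheme}\label{sec:round}

We now prove Theorem~\ref{thm:round}.

\paragraph{The linear program.}
There is a variable $x_m\ge0$ for every move. Write $x_\nu$ for the sum of $x_m$ over the moves at $\nu$. We require
\[
x_{\rm root}=1,\qquad x_\mu=\sum_{m:\,\mu\in\ch(m)}x_m\quad\text{for every other node }\mu.
\]
For $s\in T_\mu$, let $e_\mu(s)$ be the sum of $x_m$ times the sign that $m$ gives to $s$. The sum ranges over the moves at or below $\mu$ that sign $s$.

Fix a demand pair $\{s,t\}$. A move $m$ at $\nu$ \emph{splits} the pair if $s,t\in T_\nu$ and no node of $\ch(m)$ contains both. Every selection has exactly one such move. For every splitting move we add variables $y_m^{\sigma\tau}\ge0$, for $\sigma,\tau\in\{\pm1\}$, whose sum is $x_m$. We set $y_m^{\sigma\tau}=0$ if $m$ gives $s$ the sign $-\sigma$ or gives $t$ the sign $-\tau$. For every node $\mu$ that contains $s$ but not $t$, and whose parent contains both, we require
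\begin{equation}\label{eq:consistent}
\sum_{m:\,\mu\in\ch(m)}\ \sum_{\sigma,\tau}\sigma\,y_m^{\sigma\tau}=e_\mu(s).
\end{equation}
We impose the symmetric constraints for $t$. Let $\lpcut(s,t)=\sum_m\sum_{\sigma\ne\tau}y_m^{\sigma\tau}$.

We minimize the ratio of $\sum_m x_m\,\mathrm{price}(m)$ to $\sum\dm(s,t)\,\lpcut(s,t)$. This is a linear-fractional program of polynomial size. Every selection gives an integral solution with its own price and demand. Hence the optimum $\lambda^*$ is at most the ratio of every selection.

\paragraph{The rounding.}
Start at the root. At each node $\nu$ that is reached, independently choose the move $m$ with probability $x_m/x_\nu$. By induction $\nu$ is reached with probability $x_\nu$, and $m$ is used with probability $x_m$. Let $\algcut(s,t)$ be the probability that $s$ and $t$ receive different signs.

\begin{lemma}\label{lem:three}
$\algcut(s,t)\ge\frac7{16}\lpcut(s,t)$.
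\end{lemma}
\begin{proof}
For a splitting move $m$ with $x_m>0$, let $f_m$ be the expected sign of $s$ given that $m$ is used. If $m$ signs $s$, then $f_m$ is that sign. Otherwise $f_m=e_\mu(s)/x_\mu$ for the node $\mu\in\ch(m)$ that contains $s$. Define $g_m$ in the same way for $t$. Given $m$, the two signs are independent.

The variables $y$ form a probability distribution on triples $(m,\sigma,\tau)$. Under this distribution
\[
\algcut(s,t)=\tfrac12\,\mathbb E[1-f_mg_m],\qquad\lpcut(s,t)=\tfrac12\,\mathbb E[1-\sigma\tau].
\]
We have $\mathbb E[f_m(f_m-\sigma)]=0$. Indeed, the moves that sign $s$ contribute nothing, and the moves that pass $s$ to a given node $\mu$ share one value of $f_m$, so their contributions cancel by~\eqref{eq:consistent}. Likewise $\mathbb E[g_m(g_m-\tau)]=0$. For all $f,g\in[-1,1]$,
\[
1-fg+\frac{f(f-\sigma)+g(g-\tau)}2=1+\frac{(f-g)^2}2-\frac{\sigma f+\tau g}2\ge\frac7{16}(1-\sigma\tau).
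\]
For $\sigma=\tau$ the middle expression is nonnegative. For $\sigma=-\tau$ it equals $1+(w^2-w)/2\ge7/8$, where $w=\sigma(f-g)$. Taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Lemma~\ref{lem:three}, the price minus $\frac{16}7\lambda^*$ times the separated demand has expectation at most $0$. This expectation is affine in the move distribution of any one node, and the formulas above evaluate it in polynomial time. We can therefore fix the moves one node at a time without increasing it. The final selection has positive price, and hence positive demand. Soundness gives the claim.
\end{proof}

\begin{remark}
A factor $2$ is stated in~\cite{CMV} for a rounding of this kind. We do not rely on that statement, and for our rounding the loss can exceed $2$. On a path $s,u,v,t$, take a uniformly random signing that cuts exactly one edge. Sample $(u,v)$ jointly, then $s$ given $u$, and $t$ given $v$. The endpoints are separated with probability $13/27$ instead of $1$.
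\end{remark}

\section{Shallow Schemes for Planar Graphs}\label{sec:scheme}

This section proves Theorem~\ref{thm:scheme}. The instance is normalized, and all hidden constants depend on $\eps$. Since capacities are $1$,
\begin{equation}\label{eq:robust}
\dm(D)\le|D|/\Phi\qquad\text{for every even set }D.
\end{equation}
Changing a cycle in a few edges therefore costs only a little demand.

The construction uses four kinds of objects. A \textbf{loop} is the solution that we aim for. \textbf{Portals} and \textbf{walls} describe its pieces, and \textbf{corridors} are the nodes of the scheme.

\subsection{Loops}

Fix a shortest path $C(w,w')$ for every ordered pair of vertices of $H$.

\begin{lemma}\label{lem:loop}
There are a constant $r=r(\eps)\ge3$ and a path $A=a_0a_1\cdots a_M$ in $H$ with $M\ge n^2/2$ such that
\begin{equation}\label{eq:quasi}
|i-j|\le r\,d(a_i,a_j)\quad\text{for all }i,j,
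\end{equation}
and such that $C=C(a_0,a_M)$ satisfies $M+|C|\le(1+\eps)\Phi\dm(A+C)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:subadd}, some simple cycle $\gamma$ is optimal. View it as a walk, and choose an integer $r_0\ge 2$ with $(r_0+1)/(r_0-1)\le1+\eps$. While the walk has positive length, take a shortest subwalk whose length $\ell$ exceeds $r_0$ times the distance $d_0$ between its ends. One exists, because the walk is closed. Replace it by the fixed shortest path between its ends, and record the loop formed by the subwalk and that path.

Each step shortens the walk by at least $(1-1/r_0)\ell$ and records a loop of length at most $(1+1/r_0)\ell$. So the loops have total length at most $(1+\eps)|\gamma|$. They sum to $\gamma$, so by~\eqref{eq:subadd} one of them has length at most $(1+\eps)\Phi$ times its demand. Let $A$ be its subwalk.

This loop is nonempty modulo $2$, so $\ell+d_0\ge n^2$ and $\ell\ge n^2/2$. By minimality, all proper subwalks of $A$ satisfy~\eqref{eq:quasi} with $r_0$ in place of $r$. In particular $\ell-1\le r_0(d_0+1)$. As $n$ is large, this forces $d_0\ge1$, and then $\ell\le3r_0d_0$. Take $r=3r_0$.
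\end{proof}

Fix $A$ and $C$ for the analysis; the algorithm does not know them. Set
\[
\kappa=\frac1{2400r^2},\qquad K=\frac2\kappa.
\]
Let $b$ and $\Gamma$ be the least powers of two with $b\ge\sqrt{\log n}$ and $\Gamma\ge\log^3n$. A \emph{scale} is a power of two $\Lambda\le2N$.

\subsection{Portals and Walls}

Fix a breadth-first search tree of $H$, and measure depth in it. For $R\subseteq V(H)$, Lemma~\ref{lem:sep} gives a union $\Sep(R)$ of at most $3b^2$ root paths. It also partitions $R\setminus\Sep(R)$ into at most $2b+1$ \emph{groups} of size at most $|R|/b$. Every connected subset of $R\setminus\Sep(R)$ lies in one group.

Let $\Lambda\ge2\Gamma$ be a scale, put $\rho=\Lambda/\Gamma$, and let $z\in V(H)$. The \emph{portals} for $(R,\Lambda,z)$ are the vertices of $\Sep(R)$ that lie within distance $3\Lambda$ of $z$ and have depth divisible by $\rho/2$. Their depths lie in an interval of length $6\Lambda$, so there are at most $3b^2(12\Gamma+1)$ of them.

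When we cut $A$ at an index $j$, we have to keep its two halves apart. Define the \emph{cones}
\[
\cone_j^-=\bigcup_{i<j}B\bigl(a_i,\kappa(j-i)\bigr),\qquad\cone_j^+=\bigcup_{i>j}B\bigl(a_i,\kappa(i-j)\bigr).
\]
Suppose that $x\in\cone_j^-$ lies in the ball around $a_{j-t}$, and that $x'\in\cone_j^+$ lies in the ball around $a_{j+t'}$. By~\eqref{eq:quasi},
\begin{equation}\label{eq:cones}
d(x,x')\ge(t+t')/(2r).
\end{equation}
In particular the two cones are disjoint.

\begin{lemma}\label{lem:walls}
Given $z\in V(H)$ and a scale $\Lambda\ge2\Gamma$, we can compute, without knowing $A$, a family $\mathcal W(z,\Lambda)$ of $(\log n)^{O(1)}$ vertex sets, called \emph{walls}, with the following property. Let $\rho=\Lambda/\Gamma$. If $d(z,a_j)\le\rho/2$, then some wall $W$ satisfies, for all $x$ with $\rho<d(x,z)\le4\Lambda$,
\[
x\in\cone_j^-\Rightarrow x\in W,\qquad x\in\cone_j^+\Rightarrow x\notin W.
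\]
\end{lemma}
\begin{proof}
Divide the range $\rho<d(x,z)\le4\Lambda$ into $O(\log\Gamma)$ annuli of the form $2^h\le d(x,z)<2^{h+1}$. Partition annulus $h$ according to $\mathcal P_\varrho$, where $\varrho=2^h/(200r)$, and call the resulting sets \emph{cells}.

Let $x$ be a cone point in annulus $h$, lying in the ball around $a_{j\pm t}$. Then $t/(2r)\le d(x,a_j)\le2t$. Also $d(x,a_j)$ lies between $\frac12d(x,z)$ and $\frac32d(x,z)$. Hence
\[
2^h/4\le t\le6r2^h.
\]
By~\eqref{eq:cones}, points of opposite cones in this annulus are at distance at least $2^h/(4r)>32\varrho$. So no cell meets both cones.

Moreover $d(x,a_{j\pm t})\le\kappa t\le\varrho/2$. The indices within $6r2^h$ of $j$ split into $O(r^2)$ intervals of length at most $\varrho/2$. Hence the cone points of the annulus are covered by $O(r^2)$ balls of radius $\varrho$, and they meet $O(r^2)$ cells.

In total, only $O(\log\Gamma)=O(\log\log n)$ cells meet a cone. Take a universal set of two-colorings of all cells for this many elements. For each coloring, let the union of the cells of the first color be a wall.
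\end{proof}

\subsection{Corridors}

For every ordered pair $(w^-,w^+)$ of distinct vertices of $H$, we build a separate part of the scheme. It is meant for the case $w^-=a_0$ and $w^+=a_M$. Fix faces $o^-,o^+\in V$ incident with $w^-,w^+$, respectively, and a path $\Pi$ in $G$ from $o^-$ to $o^+$. The \emph{parity} of a walk or edge set of $H$ is the number of its edges in $\Pi$, modulo $2$. For every ball $B(z,\rho)$, fix a breadth-first search tree of the ball rooted at $z$.

\begin{definition}[Corridor]
A \emph{corridor} consists of two disjoint \emph{end balls} $B^\pm=B(z^\pm,\rho^\pm)$, a set $Y\subseteq V(H)\setminus(B^-\cup B^+)$, a set $R\subseteq V(H)$, a scale $\Lambda$, and two bits $\beta,\varphi$. It determines the following objects.
\begin{itemize}
\item $X$ is the union of the components of $H[Y]$ that are adjacent to both end balls.
\item $Z$ consists of the trees of the two end balls and all edges between $X$ and $X\cup B^-\cup B^+$, including those inside $X$.
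\item $T\subseteq V$ is the set of vertices that are connected to neither $o^-$ nor $o^+$ in $G-Z$.
\item $Q$ is a shortest $z^-$--$z^+$ walk of parity $\beta$ in $Z$.
\item $L^-$ is the component of $H-(X\cup B^-\cup B^+)$ that contains $w^-$. It is empty if $w^-$ was deleted.
\item $Z^-$ consists of the tree of $B^-$ and all edges between $L^-$ and $L^-\cup B^-$, and $O^-$ is a $w^-$--$z^-$ path in $Z^-$. We define $L^+,Z^+,O^+$ symmetrically.
\item The \emph{reference cut} $S$ is one of the two sets with $\delta(S)=C(w^-,w^+)+O^-+Q+O^+$. The bit $\varphi$ says which.
\end{itemize}
If $Q$, $O^-$ or $O^+$ does not exist, the corridor is discarded.
\end{definition}

The walk $Q$ is found by a shortest path computation on two copies of $Z$, one for each parity. We use subscripts to indicate the corridor to which an object belongs.

\paragraph{Nodes.}
The children of the root are the \emph{top corridors}. They have $z^\pm=w^\pm$, any scale $\Lambda\ge2\Gamma$, radii $\rho^\pm=\Lambda/\Gamma$, the sets $Y=V(H)\setminus(B^-\cup B^+)$ and $R=V(H)$, and any bits.

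A corridor $\nu$ with $\Lambda\ge2\Gamma$ has one child $\mu$ for every combination of the following choices. Here ``portal'' refers to $(R,\Lambda,z^-)$ and $\rho=\Lambda/\Gamma$.
\begin{itemize}
\item $B_\mu^-$ is $B^-$ or $B(z,\rho)$ for a portal $z$, and likewise for $B_\mu^+$.
\item $R_\mu$ is $R$ or one of its groups. The scale $\Lambda_\mu\le\Lambda$ and the bits are arbitrary.
\item We choose a list of at most $6K+4$ sets, each of which is a wall in $\mathcal W(z,\Lambda)$ for some portal $z$, or the complement of such a wall. Then $Y_\mu$ is the intersection of these sets with
\[
\bigl(Y\cap B(z_\mu^-,2\Lambda_\mu)\bigr)\setminus(B_\mu^-\cup B_\mu^+).
\]
\end{itemize}
We discard $\mu$ unless $T_\mu\subseteq T_\nu$. The construction stops $\lceil2\log_{b/2}N\rceil+1$ levels below the top corridors.

\paragraph{Moves.}
A set of vertices signs its members $+1$ and all other vertices $-1$. There are three kinds of moves.
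\begin{itemize}
\item For each top corridor $\nu$, the root has a move with the single child $\nu$. It signs $V\setminus T_\nu$ by $S_\nu$ and has price $|C(w^-,w^+)|\ge1$.
\item Every corridor $\nu$ has a \emph{final} move with no children. It signs $T_\nu$ by $S_\nu$ and has price $|Q_\nu|$.
\item A set of at most $2b+1$ children of $\nu$ forms a move of price $0$ if the following conditions hold.
\begin{enumerate}
\item[(M1)] Their sets $T_\mu$ are pairwise disjoint.
\item[(M2)] $Q_\nu+\sum_\mu Q_\mu=\delta(F)$ for some $F\subseteq T_\nu$.
\item[(M3)] $S_\nu\triangle F$ agrees with $S_\mu$ on $T_\mu$, for each of these children.
\end{enumerate}
This move signs the rest of $T_\nu$ by $S_\nu\triangle F$.
\end{itemize}

\begin{lemma}\label{lem:sound}
The scheme can be built in polynomial time. The cut of a selection has edge set $C(w^-,w^+)+\sum Q_\nu$, where the sum ranges over its final moves. In particular the scheme is sound.
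\end{lemma}
\begin{proof}
There are polynomially many top corridors. Each corridor has $(\log n)^{O(1)}$ children, and the depth is $O(\log n/\log\log n)$. So there are $n^{O(1)}$ nodes. Each corridor has $(\log n)^{O(b)}=n^{o(1)}$ moves.

We claim that a selection starting at $\nu$ signs $T_\nu$ by $S_\nu\triangle F'$, for some $F'\subseteq T_\nu$ such that $Q_\nu+\delta(F')$ is the sum of the walks of its final moves. For a final move take $F'=\emptyset$. Otherwise take the symmetric difference of $F$ and the sets given by induction for the children, and use (M1)--(M3). For a top corridor the paths $O^\pm$ are empty, and the lemma follows.
\end{proof}

The next lemma contains the topological facts needed to verify (M2) and (M3).

\begin{lemma}\label{lem:topo}
Every corridor has the following properties.
\begin{enumerate}
\item Every even set $D\subseteq Z$ of parity $0$ equals $\delta(F)$ for some $F\subseteq T$.
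\item No face incident with $L^-$ or $L^+$ belongs to $T$.
\item If $D$ is an even subset of $Z^-$ or of $Z^+$, then all of $T$ lies on one side of $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the first claim, $o^-$ and $o^+$ lie on the same side of $D$. Let $F$ be the other side. The second claim follows from Observation~\ref{obs:side}, because $\delta(T)\subseteq Z$ and $o^\pm\notin T$.

For the third claim let $D\subseteq Z^-$. The set $X\cup B^+$ is connected, and no edge of $D$ has an end in it. So $D=\delta(F)$ for a set $F$ that contains no face incident with $X$. Consider an edge of $\delta(F\cap T)$. It lies in $\delta(T)\subseteq Z$, or it is an edge of $D$ with a face in $T$. In the latter case it has no end in $L^-$, by the second claim, so it belongs to the tree of $B^-$. In both cases it lies in $Z$. It has no end in $X$, since one of its faces is in $F$. Thus $\delta(F\cap T)$ is an even subset of two disjoint trees, and so it is empty. As $G$ is connected and $o^-\notin T$, we get $F\cap T=\emptyset$.
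\end{proof}

\subsection{Following the Loop}

It remains to find a good selection. Let $w^-=a_0$ and $w^+=a_M$. We recursively attach corridors to index intervals $[p,q]$ of $A$, and we choose their bits at the end. The objects $X,Z,T,L^\pm,Z^\pm$ do not depend on the bits. Write $\ell=q-p$ and
\[
\Tube(p,q)=\bigcup_{p<i<q}B\bigl(a_i,\kappa\min\{i-p,q-i\}\bigr).
\]
The \emph{core} is the set of indices in $[p+K\rho^-,\,q-K\rho^+]$. We maintain four invariants.
\begin{enumerate}
\item[(I1)] $\Lambda$ is the least power of two that is at least $\ell$, and $\Lambda/\Gamma\le\rho^\pm\le\ell/K$. Also $d(z^-,a_p)\le\rho^-/2$ and $d(z^+,a_q)\le\rho^+/2$.
\item[(I2)] $\Tube(p,q)\setminus(B^-\cup B^+)\subseteq Y$.
\item[(I3)] $a_i\in R$ for every $i$ in the core.
\item[(I4)] $L^-\cup B^-$ is connected and contains $w^-$, and likewise for $L^+\cup B^+$ and $w^+$.
\end{enumerate}
We start with $[0,M]$ and the top corridor of the appropriate scale. For large $n$, its end balls are disjoint by~\eqref{eq:quasi} and the invariants hold.

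Let $p'$ be the last index in $[p,q]$ with $a_{p'}\in B^-$, and let $q'$ be the first with $a_{q'}\in B^+$. By~\eqref{eq:quasi}, $p'-p\le2r\rho^-$ and $q-q'\le2r\rho^+$. By (I1) and (I2), the vertices $a_i$ with $p'<i<q'$ form a nonempty path in $X$, which includes the core. The \emph{route} of the interval goes from $z^-$ to $a_{p'}$ in the tree of $B^-$, then along $A$ to $a_{q'}$, and then to $z^+$ in the tree of $B^+$. It is a walk in $Z$ of length at most $\ell+\rho^-+\rho^+$.

\paragraph{Splitting an interval.}
The interval is a \emph{leaf} if $\ell\le\Gamma$ or $\ell\le bK(\rho^-+\rho^+)$. Otherwise let $\nu$ be its corridor, and put $\rho=\Lambda/\Gamma\le\rho^\pm$.

Call a core index $t$ a \emph{touch} if $a_t\in\Sep(R)$. Divide $[p,q]$ into $b$ equal parts, and mark the first and the last touch in each part that has one. Let $j_1<\dots<j_{k-1}$ be a maximal set of marked indices with pairwise differences at least $K\rho$. Put $j_0=p$ and $j_k=q$. Then $1\le k\le2b+1$. The $i$-th child interval is $[j_{i-1},j_i]$, and $\ell_i$ denotes its length.

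For $0<h<k$, walk from $a_{j_h}$ towards the root of the search tree until the depth is divisible by $\rho/2$. This gives a portal $z_h$ with $d(z_h,a_{j_h})\le\rho/2$. Let $B_h=B(z_h,\rho)$, and let $W_h\in\mathcal W(z_h,\Lambda)$ be the wall that Lemma~\ref{lem:walls} gives for $j_h$. Put $B_0=B^-$ and $B_k=B^+$.

The $i$-th child has end balls $B_{i-1}$ and $B_i$, and its scale $\Lambda_i$ is given by (I1). Its list uses the walls $W_h$, $0<h<k$, for which
\begin{itemize}
\item $j_h$ is an end of the $i$-th interval, or
\item $j_h$ is within $3K\ell_i$ of the $i$-th interval and is the nearer end of another child interval of length at least $\ell_i$.
\end{itemize}
There are at most $2+2(3K+1)$ such walls. We list $W_h$ if $h\ge i$, and its complement if $h<i$. This defines $Y_i$.

\begin{lemma}\label{lem:disjoint}
The sets $B_0,\dots,B_k,Y_1,\dots,Y_k$ are pairwise disjoint. Every child satisfies (I1) and (I2), and $Z_i\subseteq Z_\nu$.
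\end{lemma}
\begin{proof}
Let $\rho_h$ be the radius of $B_h$. By construction $|j_h-j_{h'}|\ge K\rho_h$ whenever $h'\ne h$, which gives (I1). Also $B_h\subseteq B(a_{j_h},\frac32\rho_h)$. By~\eqref{eq:quasi} the balls are pairwise disjoint. Since $\kappa K=2$,
\begin{equation}\label{eq:ballcone}
B_h\subseteq\cone^-_{j_{h'}}\ \text{ if }h<h',\qquad B_h\subseteq\cone^+_{j_{h'}}\ \text{ if }h>h'.
\end{equation}
The ball $B(z_i^-,2\Lambda_i)$, which contains $Y_i$, lies within distance $4\Lambda$ of every $z_h$. So Lemma~\ref{lem:walls} applies to $W_h$ at all of its points outside $B_h$.

\emph{The tubes.} The tube of the $i$-th child lies in $\Tube(p,q)$ and in $B(z_i^-,2\Lambda_i)$. It lies in $\cone^-_{j_h}$ for $h\ge i$, and in $\cone^+_{j_h}$ for $h<i$. By~\eqref{eq:ballcone} and the disjointness of opposite cones, it misses every ball other than $B_{i-1}$ and $B_i$. Hence its points outside these two balls lie in $Y$ and in all listed sets. This is (I2).

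\emph{Balls against the sets $Y_i$.} By definition $Y_i$ misses $B_0,B_k,B_{i-1}$ and $B_i$. If $i<h<k$, then $B_h\subseteq\cone^+_{j_i}\setminus B_i$, while $Y_i\subseteq W_i$. So $Y_i$ misses $B_h$. The case $0<h<i-1$ is symmetric.

\emph{Two sets $Y_i,Y_{i'}$.} Let $\ell_i\le\ell_{i'}$ and $i<i'$; the case $i>i'$ is symmetric. Put $h=i'-1$, so that $Y_{i'}\cap W_h=\emptyset$. If the $i$-th child lists $W_h$, we are done. Otherwise $j_h-j_i>3K\ell_i$. Then $Y_i\subseteq B(a_{j_{i-1}},5\ell_i)\subseteq\cone^-_{j_h}$, and $Y_i$ misses $B_h$. So again $Y_i\subseteq W_h$.

\emph{Nesting.} For $0<h<k$, the ball $B_h$ lies in $\Tube(p,q)$ and misses $B^\pm$, so it lies in $Y$. It is connected and contains $a_{j_h}\in X_\nu$, so it lies in $X_\nu$. A component of $H[X_i]$ lies in $Y$, and it is adjacent either to such a ball or to both $B^-$ and $B^+$. So $X_i\subseteq X_\nu$, and $Z_i\subseteq Z_\nu$ follows.
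\end{proof}

\begin{lemma}\label{lem:progress}
The sets $R_i$ can be chosen so that (I3) holds and every child has $\ell_i\le2\ell/b$ or $|R_i|\le|R|/b$.
\end{lemma}
\begin{proof}
The core of a child lies in the core of its parent. If $\ell_i\le2\ell/b$, take $R_i=R$. Otherwise we claim that the core of the child has no touch. It then lies in a single group, which we take as $R_i$.

Suppose that $t$ is a touch in the core of the child. Let $t^-\le t\le t^+$ be the marked indices of its part. By maximality, $t^-$ is at distance less than $K\rho$ from one of $j_1,\dots,j_{k-1}$. Since $t^-\le j_i-K\rho$, this forces $t^-<j_{i-1}+K\rho$. Symmetrically $t^+>j_i-K\rho$. Hence $\ell_i<\ell/b+2K\rho\le2\ell/b$, where the last step uses that the parent is not a leaf. This is a contradiction.
\end{proof}

An interval that is not a leaf has $\ell>1$ and $R\ne\emptyset$. So the recursion ends within the depth of the scheme.

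\begin{lemma}\label{lem:legal}
Every child satisfies (I4). The bits can be chosen so that all these corridors are nodes of the scheme, and so that the children of each split interval form a move.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:disjoint}, the vertices of $Z_i$ are vertices of $Z_\nu$, so $L^-_\nu\subseteq L^-_i$. For $i>1$, consider the set
\[
L^-_\nu\cup B_0\cup X_1\cup B_1\cup\dots\cup X_{i-1}.
\]
It is connected, contains $w^-$, is adjacent to $B_{i-1}$, and misses $X_i\cup B_{i-1}\cup B_i$. So it lies in $L_i^-$. This gives (I4) for all $i$, so that $O_i^-$ exists. It also gives
\begin{equation}\label{eq:left}
Z_\nu^-\cup Z_1\cup\dots\cup Z_{i-1}\subseteq Z_i^-.
\end{equation}
The symmetric statements hold on the other side. Finally, $Z_i\subseteq Z_\nu$ implies $T_i\subseteq T_\nu$.

\emph{(M1).} Let $i<i'$. We have just seen that $X_i\subseteq L^-_{i'}$ and $X_{i'}\subseteq L_i^+$. By Lemma~\ref{lem:topo}(2), no face incident with $X_i\cup X_{i'}$ lies in $T_i\cap T_{i'}$. So the even set $\delta(T_i\cap T_{i'})\subseteq Z_i\cup Z_{i'}$ lies in the trees of disjoint balls. It is therefore empty, and so is $T_i\cap T_{i'}$.

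\emph{(M2).} At a leaf, let $\beta$ be the parity of its route. At any other interval, let $\beta$ be the sum of the bits $\beta_i$ of its children. The concatenation of the routes of the leaves below $\nu$ is a walk in $Z_\nu$ of parity $\beta_\nu$, so $Q_\nu$ exists. The set $Q_\nu+\sum_iQ_i\subseteq Z_\nu$ is even and has parity $0$. Lemma~\ref{lem:topo}(1) provides $F$.

\emph{(M3).} We choose the bits $\varphi$ from the top down. The edge sets $\delta(S_\nu\triangle F)$ and $\delta(S_i)$ differ by the sum of the two even sets
\[
O_\nu^-+\sum_{h<i}Q_h+O_i^-\subseteq Z_i^-\qquad\text{and}\qquad O_i^++\sum_{h>i}Q_h+O_\nu^+\subseteq Z_i^+,
\]
where the inclusions come from~\eqref{eq:left} and its mirror image. By Lemma~\ref{lem:topo}(3), the set $S_\nu\triangle F$ agrees on $T_i$ with $S_i$ or with its complement. One of the two values of $\varphi_i$ therefore works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scheme}]
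Take the selection given by Lemma~\ref{lem:legal}, with final moves at the leaves. Let $\tilde A$ be the sum of the walks $Q$ of the leaves. By Lemma~\ref{lem:sound}, the selection has the cut $C+\tilde A$.

Let $\Sigma$ be the sum of $\rho^-+\rho^+$ over all leaves. Splitting an interval of length $\ell$ creates at most $2b$ balls of radius at most $2\ell/\Gamma$. Each ball is an end ball of at most two leaves. The intervals on one level have total length at most $M$, and there are $O(\log n)$ levels. Hence $\Sigma=O(bM\log n/\Gamma)$, and $bK\Sigma=o(M)$. At a leaf, $Q$ is no longer than the route. So the price is at most $|C|+M+\Sigma$.

To bound $|\tilde A+A|$, we compare $Q$ with the subpath $a_p\cdots a_q$ at each leaf. They always differ in at most $3\ell$ edges. There are three cases.
\begin{itemize}
\item The leaves with $\ell\le bK(\rho^-+\rho^+)$ contribute at most $3bK\Sigma=o(M)$.
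\item Suppose that $\ell\le\Gamma$ and that $z^-$ is within distance $2\Gamma$ of a branch vertex. Then the whole subpath is within distance $4\Gamma$ of that vertex. By~\eqref{eq:quasi}, the leaves of this kind near one branch vertex have total length at most $8r\Gamma$. Altogether they contribute $O(n\Gamma)=o(M)$.
\item For any other leaf, $B(z^-,2\Gamma)$ induces a path. Both $Q$ and the route stay in this path, so they are equal modulo $2$. The route differs from the subpath in at most $(2r+1)(\rho^-+\rho^+)$ edges. These leaves contribute $O(\Sigma)=o(M)$.
\end{itemize}
Thus $|\tilde A+A|=o(M)$. By~\eqref{eq:subadd}, \eqref{eq:robust} and Lemma~\ref{lem:loop},
\[
\dm(C+\tilde A)\ge\dm(C+A)-\frac{|\tilde A+A|}{\Phi}\ge\frac{M+|C|}{(1+\eps)\Phi}-\frac{o(M)}{\Phi}.
\]
For large $n$, the ratio of price to demand is at most $(1+2\eps)\Phi$.
\end{proof}

\appendix
\section{Auxiliary Lemmas}

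The first lemma is a standard rounding argument; compare~\cite{CGKL}.

\begin{lemma}\label{lem:normal}
Fix $\eps>0$. An $\alpha$-approximation for normalized instances with large parameter gives a $(1+\eps)\alpha$-approximation for planar edge sparsest cut, with polynomial overhead.
\end{lemma}
\begin{proof}
Let $G$ be connected with $n$ vertices. If $n$ is bounded in terms of $\eps$, use brute force. Otherwise delete loops and merge parallel edges, so that there are at most $3n$ edges and $2n$ faces.

Try every value $c$ for the largest capacity of an edge in an optimal cut. Contract the edges of larger capacity, and delete the resulting loops and the demands inside contracted vertices. Skip this value if no demand remains. Round all capacities up to multiples of $\eps c/(3n)$. For the right $c$, the optimal cut survives and its capacity grows by at most $\eps c$. Every cut of the new instance is a cut of the old one with the same demand and no larger capacity.

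After rescaling, the capacities are positive integers of size $O(n/\eps)$. Replace each edge of capacity $j$ by $n^2j$ parallel unit edges drawn side by side. In the dual this subdivides the edge, and $N=O(n^4/\eps)\le n^5$.
\end{proof}

\begin{lemma}\label{lem:sep}
Let $H$ be a connected planar graph with a rooted spanning tree, let $R\subseteq V(H)$, and let $b$ be a power of two. In polynomial time we can find a union $\Sep(R)$ of at most $3b^2$ root paths, and a partition of $R\setminus\Sep(R)$ into at most $2b+1$ groups of size at most $|R|/b$, such that every component of $H-\Sep(R)$ meets at most one group.
\end{lemma}
\begin{proof}
Proceed in $\log b$ rounds. In each round, consider the components of $H$ minus the paths chosen so far that contain more than $|R|/b$ vertices of $R$. There are fewer than $b$ of them. For each one, apply the path separator theorem to $H$, with weight $1$ on the vertices of $R$ in that component and weight $0$ elsewhere. This halves the largest number of vertices of $R$ in such a component. In the end we have at most $3b\log b$ paths, and every component has at most $|R|/b$ vertices of $R$.

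Go through the components in any order and add their vertices of $R$ to the current group. Open a new group whenever the size would exceed $|R|/b$. Any two consecutive groups together have more than $|R|/b$ vertices, so there are at most $2b+1$ groups.
\end{proof}

\end{document}
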